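# Quantum violations of noncontextuality facets: a sharp threshold for prepare-and-measure scenarios

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask when quantum theory violates every nontrivial facet of the noncontextual polytope of a prepare-and-measure scenario. For scenarios built from equivalent ensembles of preparations, we show that it does whenever there are at most two ensembles or at most two measurements. The weights and the numbers of outcomes are arbitrary. We then show that both conditions are sharp. There is a scenario with three measurements, and one with three ensembles, having a nontrivial facet that no quantum system of any dimension violates. Both come from a two-party facet Bell inequality with no quantum violation, which answers the bipartite case of a question of Gill in the negative.

## I. Introduction

Prepare-and-measure experiments underlie many tasks in quantum information, and generalized noncontextuality [1] gives a precise standard for calling their statistics classical. In a finite scenario the noncontextual statistics form a polytope [2]. Its facets, apart from positivity constraints, are the irreducible tests of contextuality. It is natural to ask whether quantum theory can fail each of these tests.

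Wagner, Baldijão, Tezzin and Amaral proved that it can for all compositions $\mathbb B_{\rm si}^{\boxplus n}$ of the simplest scenario [3, Lemma 4]. For Bell scenarios the same question is due to Gill [4]. Its two-party case has remained open, with several partial results pointing towards a positive answer.

In this work we find where the property stops holding. In scenarios without measurement equivalences, a single preparation equivalence always gives quantum violations of all nontrivial facets, whereas two equivalences need not. In Bell terms, every nontrivial facet is violated when one party has two settings, and this can fail when that party has three.

Section II fixes the framework. Section III A proves the positive result, Section III B constructs an inequality, and Section III C shows that it is a facet without quantum violation, with the longer proofs in the appendices. Section IV discusses earlier work and open questions.

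## II. Preliminaries

### A. Generalized contextuality

A scenario $\mathbb B$ lists finitely many preparations, finitely many measurements with finite outcome sets, and operational equivalences between mixtures of preparations. We impose no equivalences among measurements.

A *behavior* is a table $\mathsf p(b|M,P)$ respecting the equivalences. It is *noncontextual* if $\mathsf p(b|M,P)=\int\xi(b|M,\lambda)\,d\mu_P(\lambda)$ for response functions $\xi$ and probability measures $\mu_P$ obeying the equivalences. It is *quantum* if $\mathsf p(b|M,P)=\operatorname{Tr}\rho_PE_{b|M}$ for POVMs and density operators obeying the equivalences, in any dimension.

The noncontextual behaviors form a polytope $NC(\mathbb B)$. A facet is *trivial* if some probability vanishes on all of it. Every nontrivial facet thus contains a strictly positive behavior.

The composition $\boxplus$ of Ref. [3] juxtaposes scenarios on disjoint sets of preparations, possibly with shared measurement labels. Its noncontextual polytope is the product of those of the factors [3, Theorem 2].

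**Definition 1 (Ensemble scenario).** The preparations are $P_{a|x}$, with weights $\pi(a|x)>0$ summing to one for each *ensemble* $x$. The equivalences state that the mixture $\sum_a\pi(a|x)P_{a|x}$ is the same for all $x$.

The simplest scenario $\mathbb B_{\rm si}$ has two ensembles of two equiprobable preparations, and two binary measurements.

### B. The associated Bell scenario

The following correspondence is known; see Ref. [5] for a general treatment.

**Lemma 1.** *The map $\mathsf q(a,b|x,y)=\pi(a|x)\,\mathsf p(b|M_y,P_{a|x})$ is an affine bijection from the behaviors of an ensemble scenario onto the no-signalling behaviors with Alice's marginal $\pi$. It matches noncontextual with local behaviors, and quantum with quantum behaviors.*

*Proof.* The equivalences become the no-signalling conditions on Bob's marginal. Given a noncontextual model, take the common average measure as shared randomness, and the density of $\pi(a|x)\mu_{P_{a|x}}$ as Alice's response. Given a quantum model, purify the common average state; each of its ensembles is then steered by a measurement of Alice [6]. Conditioning on $a$ gives both converses. ∎

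Deterministic strategies affinely span the no-signalling behaviors, so we identify an affine functional with its values on them. A strategy is *tight* for a valid inequality $F\ge0$ if it gives $F=0$. For nonconstant $F$, the inequality is a facet exactly when every functional vanishing on the tight strategies is a multiple of $F$. We say that it has *full support* if every event $(a,b|x,y)$ occurs in some tight strategy.

## III. Results

### A. Two ensembles or two measurements

**Lemma 2.** *Suppose one party has two settings. Every valid Bell inequality $F\geq0$ with full support and $F\not\equiv0$ is violated by a maximally entangled pair of qubits.*

*Proof.* Let Bob have two settings, and write
$$F=\sum_x\big[g_x(a_x,b_1)+h_x(a_x,b_2)\big].$$
Fix $x$ and two outcomes $\alpha\ne\alpha'$. Put $u(b_1)=g_x(\alpha',b_1)-g_x(\alpha,b_1)$ and $v(b_2)=h_x(\alpha',b_2)-h_x(\alpha,b_2)$. A tight strategy with $a_x=\alpha$ has $u+v\ge0$, and one with $a_x=\alpha'$ has $u+v\le0$.

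By full support, some tight strategy $(a^0,b^0)$ has $a^0_x=\alpha$ and $u(b_1^0)=\min u$. Hence $\min u+\max v\ge0$. Another has $a_x=\alpha'$ and $v=\max v$, so $\min u+\max v\le0$. It follows that $u+v=0$ at $b^0$, and $(a^0,b^0)$ is tight with either value $\alpha,\alpha'$ of $a_x$. Symmetrically, $\max u+\min v=0$, and some $(a^1,b^1)$ with $u(b^1_1)=\max u$ is tight with either value.

Suppose $u$ is not constant. Share $(|00\rangle+|11\rangle)/\sqrt2$ and measure as follows.

- On setting $x$, Alice measures $\sigma_X$ and answers $\alpha'$ for $+1$ and $\alpha$ for $-1$.
- On setting 1, Bob measures $\cos\theta\,\sigma_Z+\sin\theta\,\sigma_X$.
- On all other settings the parties measure $\sigma_Z$.

In the last two cases they follow strategy $0$ on result $+1$ and strategy $1$ on result $-1$. At $\theta=0$ the behavior is a mixture of four tight strategies, so $F=0$. Only the pair of settings $(x,1)$ changes to first order, and
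$$\frac{dF}{d\theta}\Big|_{\theta=0}=\frac{\min u-\max u}{4}<0 .$$
This gives a violation.

Otherwise, for every $x,\alpha,\alpha'$, the function $u$ is constant and $v=-u$. Then $F$ does not depend on Alice's strategy, so $F=g(b_1)+h(b_2)$. Full support forces $g$ and $h$ to be constant and $F\equiv0$, which was excluded. ∎

**Theorem 1.** *In an ensemble scenario with at most two ensembles or at most two measurements, every strictly positive noncontextual behavior is in the relative interior of the quantum set. In particular, every nontrivial facet has a quantum violation.*

*Proof.* If a party has one setting, all no-signalling behaviors are local and the claim is immediate. Otherwise, suppose a strictly positive local behavior $\mathsf q^*$ is not interior to the quantum set of the Bell scenario. By convexity, some $F\not\equiv0$ is nonnegative on that set and vanishes at $\mathsf q^*$. The deterministic strategies in a local model of $\mathsf q^*$ are all tight, so $F$ has full support. This contradicts Lemma 2. Now restrict to Alice's marginal $\pi$ and apply Lemma 1. ∎

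**Corollary 1.** *Every nontrivial facet has a quantum violation in any $\boxplus$-composition of scenarios that each have at most one preparation equivalence and no measurement equivalence.*

*Proof.* After cancelling common terms, an equivalence equates two ensembles. Preparations not involved in it form a factor with one ensemble. A facet of a product is a facet of one factor times the other factors, and quantum realizations of the factors combine by direct sum. Apply Theorem 1 to that factor. ∎

This contains the result for $\mathbb B_{\rm si}^{\boxplus n}$. It also covers the cloning scenario of Ref. [7], through its decomposition in Ref. [3].

### B. A majority inequality

We now construct an inequality in which Bob has three settings. Each outcome of each setting casts a vote $\pm1$ at every point of a large set. Alice is rewarded for announcing the majority at the points she is asked about.

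Let $k$ be a large integer, $\Gamma=\mathbb F_2^{10k}$, and $\chi_y(p)=(-1)^{p_y}$ for $y=1,2,3$.

**Lemma 3.** *For all large $k$ there are subgroups $H_{yi}\subset\Gamma$ of order $4^k$, with $y\le3$ and $i\le k$, whose cosets have the following properties. Call a coset of some $H_{yi}$ a $y$-move, and let $y\ne z$.*

1. *The function $\chi_y\chi_z$ sums to zero on every $y$-move. A $y$-move and a $z$-move are disjoint or meet in two points, at which $\chi_y\chi_z$ has opposite signs. A 1-move, a 2-move and a 3-move share at most one point.*
2. *If $E$ is a move or a point and $p\notin E$, at most two moves through $p$ meet $E$.*
3. *Let $E$ be a union of at most three moves or points. Any two points outside $E$ are joined by a chain of pairs $S_y\cap S_z$, where the $y$-move $S_y$ and the $z$-move $S_z$ both miss $E$.*

The proof is in Appendix A. For a family $D$ of pairwise disjoint $y$-moves, let $\chi_y^D=\chi_y(1-2\sum_{S\in D}1_S)$, and call this a *$y$-word*. By part 1, words of different settings are orthogonal. Any three signs satisfy $|w_1+w_2+w_3|=(3+w_1w_2+w_2w_3+w_1w_3)/2$. So any three words, one for each setting, obey
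$$\sum_{p\in\Gamma}|w_1(p)+w_2(p)+w_3(p)|=\tfrac32|\Gamma|. \tag{1}$$

Put $n=165k$ and $K=32^k$. The outcome of Bob's setting $y$ is a string $r_y\in\{\pm1\}^n$. We write $r=(r_1,r_2,r_3)$, which has $3n$ bits.

**Marked points.** Choose two *punctures*, $O=\{o,o'\}$. For every pair of distinct bits choose $K$ *test pairs* of points, each containing one point for each of the two bits. We require two things.

- At a point for a bit of setting $y$, we have $\chi_y=1$ and the other two characters are opposite.
- Moves through different marked points (punctures or test points) are disjoint.

A greedy choice works. There are $O(k^232^k)$ marked points, each excludes at most $9k^216^k$ points, and each sign pattern of $(\chi_1,\chi_2,\chi_3)$ occurs at $2^{10k}/8$ points.

For each test point of a bit of setting $y$, fix a $y$-move through it and call it a *carrier* of that bit. The carriers are pairwise disjoint and miss $O$.

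**Bob's votes.** There are at most $(1+k2^{8k})^4\le2^{33k}$ families of at most four disjoint $y$-moves. Split $r_y$ into $33k$ groups of five bits, and fix a surjection from the $33k$ group products onto these families. Let $D(r_y)$ be the resulting family. Define two $y$-words.

- The *default word* $d_y$ is $\chi_y$ with its sign reversed on the carriers of the bits of $r_y$ that equal $-1$.
- The *voting word* $w_y$ is $\chi_y$ with its sign reversed on the members of $D(r_y)$, and on those carriers of bits equal to $-1$ that miss every member of $D(r_y)$.

A point where $w_y\ne d_y$ is a *defect*. Defects lie in members of $D(r_y)$ or in carriers meeting them. Each outcome $r_y$ therefore has at most $s:=8\cdot16^k$ defects.

**Alice's settings.** Partition $\Gamma\setminus O$ into *blocks*, namely the test pairs and the remaining single points. Alice's setting is a block $x$, and her outcome is a sign $a_p$ for each $p\in x$.

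**Definition 2.** The *majority inequality* is
$$W:=\sum_{p\notin O}\sum_{y=1}^3\big\langle a_p\,w_y(p)\big\rangle\le\beta:=\tfrac32|\Gamma|-2 , \tag{2}$$
where each term is evaluated with Alice's setting being the block of $p$ and Bob's setting being $y$.

By (1) this is a valid Bell inequality, because each puncture contributes at least 1 to (1). Call $r$ *good* if the three votes are not unanimous at either puncture. A strategy is tight exactly when $r$ is good and every $a_p$ is the majority vote at $p$.

### C. A facet without quantum violation

**Theorem 2.** *For all sufficiently large $k$, inequality (2) is a facet of the local polytope, has full support, and is satisfied by all quantum behaviors.*

The facet property is proved in Appendix B and the quantum bound in Appendix C. The idea is as follows.

At a test point without defects, two votes cancel and the majority is one of Bob's bits. The test pairs thus ask Alice to predict every pair of bits, which penalizes noncommutativity of Bob's measurements with weight $K$. Entanglement can help only through the defects, and its gain is at most $s$ times a polynomial in $n$ times the same measure of noncommutativity. The penalty wins.

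Defects are rare for each outcome, but they can be placed anywhere at no classical cost. This supplies enough tight strategies to span a facet.

**Theorem 3.** *There is an ensemble scenario with three measurements, and one with three ensembles, whose noncontextual polytope has a nontrivial facet with no quantum violation.*

*Proof.* Let $\mathsf q^*$ be the uniform mixture of the tight strategies of (2). It is strictly positive and lies in the relative interior of the facet. Near $\mathsf q^*$ the local polytope is therefore the half-space $W\le\beta$.

Let either party play the role of the preparing party in Lemma 1, with $\pi$ its marginal in $\mathsf q^*$. The coefficient $\sum_yw_y(p)$ of $a_p$ is odd and depends on $r$, so $W$ is not a function of one party's marginals. Hence $W$ is not constant on the slice with marginal $\pi$, and it defines a facet of that slice of the local polytope. This facet contains $\mathsf q^*$, so it is nontrivial. Theorem 2 excludes a quantum violation.

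If Alice prepares, there are three measurements. If Bob prepares, there are three ensembles. ∎

The proof also shows that the quantum and noncontextual sets coincide in a whole neighborhood of a strictly positive boundary point.

## IV. Discussion

Theorems 1 and 3 give a sharp threshold, both in the number of measurements and in the number of ensembles. With two of either, every nontrivial facet witnesses quantum contextuality. With three, a facet may be respected by all of quantum theory.

### A. Relation with previous work

Corollary 1 extends Ref. [3] from copies of $\mathbb B_{\rm si}$ to factors with arbitrary weights and arbitrary numbers of preparations, measurements and outcomes. It does not need a list of the facets.

For two-party Bell inequalities, the earlier general results are positive. Escolà, Calsamiglia and Winter proved a quantum violation for all nontrivial facet correlation inequalities [8]. Ramanathan proved that all nontrivial facets are violated by almost-quantum correlations [9]. Yang and Qian proved a two-qubit violation when one party has two settings, one of them binary [10]. Lemma 2 removes that restriction on the outcomes, and Theorem 2 shows that the result of Ref. [9] does not extend to quantum correlations. Nontrivial facets without quantum violation were previously known for three or more parties [11, 12].

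Some of our tools are borrowed. Enforcing approximate commutation by asking for pairs of answers, and rounding by sequential measurement, come from the theory of entangled-prover games [13, 14]. Lemma 3 uses the expansion of random Cayley graphs [15]. The new step is to make such tests part of a facet, on which no test can be passed by all tight strategies.

### B. Further directions

Our example is very large and rests on a probabilistic existence argument. We have not tried to minimize it. We do not know whether a counterexample exists with three settings for both parties, or with binary outcomes throughout. It is also open how Theorem 1 changes when measurement equivalences are imposed.

## Appendix A: Proof of Lemma 3

For each unordered pair of labels $yi,zj$ with $y\ne z$, choose a generator $e_{yi,zj}$ independently and uniformly from $\{p:\chi_y\chi_z(p)=-1\}$. Let $H_{yi}$ be spanned by the $2k$ generators with label $yi$. With probability tending to one, both of the following hold.

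(a) *The generators belonging to any four subgroups are linearly independent.* There are at most $8k$ of them, so the total failure probability is at most $(3k)^4\cdot8k\cdot2^{8k}/2^{10k-1}$.

(b) *For each $y\ne z$, the Cayley graph of the $k^2$ generators $e_{yi,zj}$ has all nontrivial eigenvalues at most $k^2/2$.* The eigenvalues are the sums $\sum_{ij}\chi(e_{yi,zj})$ over characters $\chi$. For $\chi=\chi_y\chi_z$ the sum is $-k^2$. For any other nontrivial $\chi$ it is a sum of independent uniform signs. By Hoeffding's inequality the total failure probability is at most $3\cdot2^{10k}e^{-k^2/8}$.

Each generator has exactly two labels. By (a), $H_{yi}\cap H_{zj}=\{0,e_{yi,zj}\}$, and three distinct subgroups intersect trivially. This gives part 1, and part 2 when $E$ is a point.

Suppose three moves $p+H'$, $p+H''$, $p+H'''$ meet $E=q+H$, where $p\notin E$. Then these three subgroups differ from $H$, and (a) gives
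$$p+q\in(H+H')\cap(H+H'')\cap(H+H''')=H .$$
This is a contradiction, which completes part 2.

For part 3, the edges of the Cayley graph in (b) are exactly the pairs $S_y\cap S_z$. Keep those for which both moves miss $E$. By part 2, at most $6k$ edges are discarded at each point outside $E$. If the remaining graph on $\Gamma\setminus E$ were disconnected, it would have a component $A$ with $|A|\le|\Gamma|/2$. At most $6k|A|$ edges of the Cayley graph would leave $A$.

In a regular graph of degree $k^2$ with second eigenvalue $\lambda_2$, at least $(k^2-\lambda_2)|A||\Gamma\setminus A|/|\Gamma|$ edges leave $A$ [16]. By (b) this is at least $k^2|A|/4$, a contradiction for $k>24$. ∎

## Appendix B: The inequality is a facet

Every affine functional has the form
$$F(a,r)=\sum_\xi a_\xi\sum_{y=1}^3f_{y,\xi}(r_y),\qquad a_\xi=\prod_{p\in\xi}a_p ,$$
where $\xi$ runs over the empty set, the single points outside $O$, and the test pairs. Suppose $F$ vanishes on all tight strategies. We show that it is a multiple of $W-\beta$.

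Let $h(r)$ be the value of $F$ when
$$a_p=\tfrac12(w_1+w_2+w_3-w_1w_2w_3)(p),$$
which is the majority vote. Then $h=0$ on good triples. In computations with $h$, the symbol $a_p$ denotes this majority, including for $p\in O$.

### 1. Difference operators

Let $D$ be a family of at most four disjoint $y$-moves. Fix values of the group products that map to $D$, and let $r_y$ be uniform among the strings with these products. For any function $f$ of $r_y$, define
$$\nu_D(f)=\mathbb E\Big[f(r_y)\sum_{|U|\le2}\prod_{i\in U}r_{y,i}\Big].$$

On these strings each vote is a constant or $\pm$ one bit, and any four bits are independent and uniform. So if $f$ is a polynomial of degree at most two in the votes, $\nu_D(f)$ is the sum of its coefficients as a multilinear polynomial in the bits. That is, **$\nu_D(f)$ is the value of the polynomial at the word $\chi_y^D$.** All strings in the average have the same votes on $O$ as $\chi_y^D$.

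Given a *background* family $D$ and a move $S$ disjoint from its members, put $\partial_S=\nu_{D\cup\{S\}}-\nu_D$. For two disjoint moves of one setting, $\partial_S\partial_{S'}$ denotes the corresponding alternating sum over four families. On a term $a_\xi f_{y,\xi}(r_y)$, a difference belonging to a setting other than $y$ simply reverses votes in $a_\xi$. In particular, it annihilates the term if its move misses $\xi$.

In every application below, the moves of two of the settings miss $O$. We put up to two moves through the punctures into the background of one of these settings, so that the two settings vote oppositely at both punctures. Lemma 3(2) lets us choose these disjoint from the other moves of that setting. All triples involved are then good, whatever the third outcome is, so the differences annihilate $h$. No family will have more than four members.

### 2. The product terms vanish

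Fix a test pair $\xi=\{p,q\}$, and for each $y$ choose $y$-moves $S_y\ni p$ and $S_y'\ni q$. No $\xi'\ne\xi$ meets both a move through $p$ and a move through $q$.

Apply $\partial_{S_2}\partial_{S_2'}\partial_{S_3}\partial_{S_3'}$ to $h$, leaving $r_1$ free. All terms with $\xi'\ne\xi$ are annihilated. What remains is $\pm4w_1(p)w_1(q)f_{1,\xi}(r_1)$ plus a function of $w_1(p),w_1(q)$. Thus $f_{1,\xi}$ depends only on these two votes, and likewise for the other settings. Therefore
$$\Phi:=a_pa_q\sum_yf_{y,\xi}\in\mathcal L\otimes\mathcal L,\qquad\mathcal L=\operatorname{span}\{a,w_1a,w_2a,w_3a\},$$
where $a$ is the majority of three signs and the tensor factors refer to $p$ and $q$.

Next choose any two settings at $p$ and any two at $q$, and apply the four corresponding differences. The two unused moves may be included in the backgrounds or not. For each $y$, the differences belonging to other settings include one at $p$ and one at $q$. So again only $\Phi$ survives. Hence $(\mathcal D\otimes\mathcal D)\Phi=0$, where $\mathcal D$ lists all mixed second differences of a function of three signs.

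The kernel of $\mathcal D$ is the four-dimensional space of affine functions. Together with $\mathcal L$ it spans all eight monomials, by the formula for $a$ and the identity $(w_y+w_z)a=1+w_yw_z$. So $\mathcal D$ is injective on $\mathcal L$, and $\Phi=0$. The product terms therefore drop out of $F$.

### 3. The linear terms

Put $\ell_{y,p}=w_y(p)f_{y,\{p\}}$. If $S_2\cap S_3=\{p,q\}$, then
$$\partial_{S_2}\partial_{S_3}a_t=-2\chi_2(t)\chi_3(t)\,w_1(t)\quad(t=p,q), \tag{B1}$$
and this difference vanishes at all other $t$.

Take $S_2,S_3$ missing $O$, and apply $\partial_{S_2}\partial_{S_3}$ to $h$. The terms with $y=1$ give $-2\chi_2(p)\chi_3(p)(\ell_{1,p}-\ell_{1,q})$. The other terms give an affine function of the votes of $w_1$ on $S_2\cup S_3$. Chaining by Lemma 3(3), and permuting the settings, we obtain two facts.

- Every difference $\ell_{y,p}-\ell_{y,q}$ is an affine function of $w_y$.
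- If $p$ and $q$ lie outside a $y$-move $S$, this function can be written without the votes on $S$.

For a $y$-move $S$ and $p\notin O$, define $\gamma_p(S)=\partial_S(\ell_{y,p}-\ell_{y,q})$ with any $q\notin S\cup O$. By these facts it depends neither on $q$ nor on the background, and it is zero for $p\notin S$.

Now take $S_1,S_2,S_3$ through $p\notin O$, at least two of them missing $O$. Such moves exist by Lemma 3(2). The second point of each pairwise intersection lies outside $O$ and outside the third move. Apply all three differences to $h$, using (B1) and its permutations. The result is
$$\sum_y\chi_y(p)\gamma_p(S_y)=0 .$$
Varying one move at a time shows that $\chi_y(p)\gamma_p(S)$ has the same value for all $y$-moves $S$ through $p$. Call it $-2\kappa_{y,p}$, so that $\sum_y\kappa_{y,p}=0$.

Replace $f_{y,\{p\}}$ by $f_{y,\{p\}}-\kappa_{y,p}$. This leaves $F$ unchanged and makes every $\gamma_p(S)$ zero. The affine functions $\ell_{y,p}-\ell_{y,q}$ are then unchanged by every move, so they are constant on words. Hence
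$$\ell_{y,p}=c_y(r_y)+\theta_{y,p}$$
for some functions $c_y$ and constants $\theta_{y,p}$.

We have $2aw_1=1+w_1w_2+w_1w_3-w_2w_3$, and similarly for the other settings. Orthogonality of words then gives
$$\sum_{p\notin O}a_pw_y(p)=\tfrac12|\Gamma|-a_ow_y(o)-a_{o'}w_y(o'). \tag{B2}$$

Apply $\partial_{S_2}\partial_{S_3}$ to $h$ once more, with both moves missing $O$. By (B2) the terms containing $c_y$ are annihilated. The rest shows that $\theta_{2,p}+\theta_{3,p}-\theta_{1,p}$ agrees at the two points of $S_2\cap S_3$, and so is independent of $p$. The same holds with the settings permuted. Thus each $\theta_{y,p}$ is independent of $p$, and we absorb it into $c_y$. We have reached
$$F=\sum_y\Big[c_y(r_y)\sum_{p\notin O}a_pw_y(p)+f_{y,\emptyset}(r_y)\Big].$$

### 4. The punctures

Write $\sigma_y=w_y(o)$. On the six non-unanimous sign patterns the majority is $m=\sigma_1+\sigma_2+\sigma_3$. Put $t_y=\sigma_ym$, which is $-1$ exactly when $y$ is outvoted. On these six patterns the $\sigma_y$ form a basis of the odd functions, the $t_y$ form a basis of the even functions, and $\sum_yt_y=1$. Primes denote the same quantities at $o'$.

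With $e_y=f_{y,\emptyset}+c_y|\Gamma|/2$, equation (B2) turns $h=0$ into
$$\sum_yc_y(r_y)(t_y+t_y')=\sum_ye_y(r_y)\qquad\text{for good }r. \tag{B3}$$

Each setting realizes all four values of $(\sigma_y,\sigma_y')$. Compare two outcomes of setting $y$ with the same values. As the other outcomes vary, $t_y+t_y'$ takes more than one value. So $c_y$ and $e_y$ depend only on $(\sigma_y,\sigma'_y)$.

Write $c_y=u_y+v_y\sigma_y+v_y'\sigma_y'+z_y\sigma_y\sigma_y'$. The left side of (B3) becomes
$$\sum_y\big[u_y(t_y+t_y')+v_y(m+\sigma_yt_y')+v_y'(m'+\sigma_y't_y)+z_y(m\sigma_y'+\sigma_ym')\big].$$
The right side is a combination of the functions $1,\sigma_y,\sigma_y',\sigma_y\sigma_y'$, which are linearly independent on good triples. We separate the terms by their parity at the two punctures.

- The mixed-parity parts give $v_y=v_y'=0$, since $t_y$ and $t_y'$ are not constant.
- The odd-odd part gives $z_y+z_{\tilde y}=0$ for all $y\ne\tilde y$, so every $z_y$ is zero.
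- The even-even part makes $\sum_yu_yt_y$ constant, so all $u_y$ equal one number $u$.

Then $\sum_ye_y=2u$ identically, and $F=u(W-\beta)$. This proves that (2) is a facet.

Finally, suppose an event never occurred in a tight strategy. Its indicator would be a nonzero multiple of $W-\beta$. But the indicator involves only one block, while $W$ depends on every $a_p$. So (2) has full support. ∎

## Appendix C: The quantum bound

By purification and Naimark dilation, we may take a unit vector $\psi$ and projective measurements $A_x(\alpha)$ and $B_y(r_y)$. We identify a function $f$ of $r_y$ with the operator $\sum_{r_y}f(r_y)B_y(r_y)$, and write $R_i$ for the observable of bit $i$. We write $|X|^2=X^\dagger X$. The letter $C$ denotes constants independent of $k$, of the state and of the measurements.

### 1. Guessing Bob's outcomes

For a vector $\phi$, not necessarily normalized, let
$$\varepsilon_{ij}(\phi)=\min_A\sum_{\alpha\in\{\pm1\}^2}\Big\langle\phi\Big|A(\alpha)\otimes\Big(\frac{1-\alpha_1R_i}2+\frac{1-\alpha_2R_j}2\Big)\Big|\phi\Big\rangle ,$$
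where the minimum is over Alice's POVMs. It is attained by weak compactness, and it is unchanged when Alice adds ancillas. Put $\varepsilon=\sum_{i<j}\varepsilon_{ij}(\psi)$.

**Lemma 4.** *After adding ancillas, Alice has a projective measurement $\{M(r)\}$ such that, with*
$$\psi_r=M(r)\psi,\qquad\eta_r=\sum_y\|(1-B_y(r_y))\psi_r\|^2,\qquad\eta=\sum_r\eta_r ,$$
*we have $\eta\le Cn^5\varepsilon$.*

*Proof.* Dilate an optimal guess for the pair $i,j$. This gives commuting $\pm1$ observables $A,A'$ of Alice with $\|(A-R_i)\psi\|\le2\sqrt\varepsilon$ and $\|(A'-R_j)\psi\|\le2\sqrt\varepsilon$. Both $R_iR_j\psi$ and $R_jR_i\psi$ are within $4\sqrt\varepsilon$ of $AA'\psi$, so $\|[R_i,R_j]\psi\|\le8\sqrt\varepsilon$.

Keep one such observable $A_i$ for each bit. A product $U$ of at most $3n$ of the $A_j$ acts on $\psi$ like the reversed product $U'$ of the $R_j$, up to an error $6n\sqrt\varepsilon$. Since $U$ commutes with Bob's operators, $\|[R_i,R_j]U'\psi\|\le Cn\sqrt\varepsilon$ for every such product. Expanding the commutator gives $\|[U',R_i]\psi\|\le Cn^2\sqrt\varepsilon$. Therefore $\|(A_i-R_i)U\psi\|\le Cn^2\sqrt\varepsilon$.

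Let Alice measure $A_1,\dots,A_{3n}$ in sequence. Measuring $A_j$ and ignoring the result is the same as applying $A_j$ with probability $1/2$. Her $i$th result thus disagrees with $R_i$ with probability
$$\tfrac14\,\mathbb E_U\|(A_i-R_i)U\psi\|^2\le Cn^4\varepsilon .$$
A union bound over the bits, and a dilation of the sequential measurement, finish the proof. ∎

### 2. An operator inequality for each block

Let $\Delta_{y,p}$ be the projector onto the outcomes of setting $y$ with a defect at $p$. Then $w_y(p)=d_y(p)(1-2\Delta_{y,p})$ and $\sum_p\Delta_{y,p}\le s$.

Since the carriers are disjoint, $d(p):=\sum_yd_y(p)$ depends on at most one bit. By (1), the sum $d_*=\sum_{p\notin O}|d(p)|$ does not depend on the bits. It is a sum of functions of single bits, so it is also constant as an operator. Define
$$G_x(\alpha)=\sum_{p\in x}\Big(|d(p)|-\alpha_p\sum_yw_y(p)\Big),\qquad G_x^0(\alpha)=\sum_{p\in x}\big(|d(p)|-\alpha_pd(p)\big)\ge0 .$$
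Then
$$W=d_*-\sum_{x,\alpha}\langle A_x(\alpha)\otimes G_x(\alpha)\rangle. \tag{C1}$$

A block involves at most two bit projectors $P_i=(1-R_i)/2$ and at most six defect projectors. We consider real noncommutative polynomials in these symbols. The *classical value* $T(t)$ of a polynomial is obtained by substituting an assignment $t$ of zeros and ones. An outcome triple $r$ determines such an assignment, and we then write $T(r)$.

Call a polynomial *defective* if each of its monomials contains a defect symbol. Call it *null* if, in addition, all its classical values vanish. Let $\Pi_x$ be the product of the factors $1-\Delta_{y,p}$, for $p\in x$ and $y\le3$, in a fixed order.

**Lemma 5.** *For each block there is a Hermitian defective polynomial $Y_x$, of degree and coefficients bounded by $C$, such that $Y_x(t)=\min_\alpha G_x(\alpha)(t)$ for all $t$, and*
$$G_x(\alpha)\ge Y_x+\tfrac12\Pi_x^\dagger G_x^0(\alpha)\Pi_x\qquad\text{for all }\alpha .$$

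*Proof.* We drop the subscript $x$. Let $Z=2\sum_{y,\,p\in x}\Delta_{y,p}$. Then
$$G(\alpha)+Z=\sum_j|L_{\alpha,j}|^2 ,$$
where the polynomials $L_{\alpha,j}$ are of two kinds. The first kind is $\sqrt{|d(p)|-\alpha_pd(p)}$, written as an affine function of one bit projector. The second kind is $(1+\alpha_pd_y(p))\Delta_{y,p}$.

For an assignment $t$, let $V_t$ be the product over the symbols $P$ of the factor $P$ or $1-P$ selected by $t$. Put the defect symbols on the right, in the order used in $\Pi$. Call $t$ *faulty* if it sets some defect symbol to 1. In that case $V_t$ is defective. Summing over sequential outcomes gives
$$1=|\Pi|^2+\sum_{t\text{ faulty}}|V_t|^2 ,$$
and hence
$$G(\alpha)+Z=\sum_j|\Pi L_{\alpha,j}|^2+\sum_{t\text{ faulty}}\sum_j|V_tL_{\alpha,j}|^2 . \tag{C2}$$
We use the following bounds, valid for $0<\delta<1$:
$$(1-\delta)|X|^2-\delta^{-1}|T|^2\le|X+T|^2\le(1+\delta)|X|^2+(1+\delta^{-1})|T|^2 .$$

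In the first sum of (C2), discard the terms of the second kind. For the others, $\Pi L-L\Pi$ is null. Taking $\delta=1/2$ shows that the first sum is at least $\frac12\Pi^\dagger G^0(\alpha)\Pi$ minus a sum of terms $C|T|^2$ with $T$ null.

For faulty $t$, the polynomial $V_tL_{\alpha,j}-L_{\alpha,j}(t)V_t$ is null. Put $g(\alpha,t)=\sum_jL_{\alpha,j}(t)^2$. Three votes cannot tie, so $g(\cdot,t)$ has a unique minimizer $\alpha(t)$. Choose $\delta$ so that $(1-\delta)g(\alpha,t)\ge(1+\delta)g(\alpha(t),t)$ for all $\alpha\ne\alpha(t)$. For these $\alpha$ the two bounds give
$$\sum_j|V_tL_{\alpha,j}|^2\ge\sum_j|V_tL_{\alpha(t),j}|^2-C\sum_T|T|^2$$
with null polynomials $T$. For $\alpha=\alpha(t)$ this holds trivially.

Now define
$$Y=\sum_{t\text{ faulty}}\sum_j|V_tL_{\alpha(t),j}|^2-Z-C\sum_T|T|^2 ,$$
where the last sum includes the null polynomials used above for every $\alpha$ and $t$. For large enough $C$ the required inequality holds, and $Y$ is defective. Its classical value is $g(\alpha(t),t)-Z(t)$ for faulty $t$, and zero otherwise. In both cases this equals $\min_\alpha G(\alpha)(t)$.

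Up to renaming the symbols there are only boundedly many kinds of block, so all bounds are uniform in $k$. ∎

### 3. The gain from the defects

Fix $r$ and write $Q_y=1-B_y(r_y)$. For a projector $P$ belonging to setting $y$, put $\tilde P=P-P(r)$. Then $\tilde P=Q_y\tilde PQ_y$ and $\|\tilde P\|\le1$.

**Lemma 6.** $\displaystyle\sum_x\langle\psi|Y_x|\psi\rangle\ge d_*-\beta-Cn^2s\,\eta .$

*Proof.* The projectors $M(r)$ commute with $Y_x$, so $\langle\psi|Y_x|\psi\rangle=\sum_r\langle\psi_r|Y_x|\psi_r\rangle$. Validity of (2) gives $\sum_xY_x(r)\ge d_*-\beta$ for every $r$. It therefore suffices to prove
$$\sum_x\big|\langle\psi_r|Y_x-Y_x(r)|\psi_r\rangle\big|\le Cn^2s\,\eta_r .$$

The operator $Y_x-Y_x(r)$ is a bounded combination of nonempty monomials in the operators $\tilde P$. Each monomial begins and ends with a projector $Q_y$, so its expectation has modulus at most $\eta_r$. We use this bound for the at most $3s$ blocks in which $r$ has a defect.

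In every other block $\tilde\Delta=\Delta$, so each monomial still contains a defect projector. Cutting at its first and last defect projectors bounds the modulus of its expectation by
$$\|\Delta u\psi_r\|^2+\|\Delta'u'\psi_r\|^2 .$$
Here $u$ and $u'$ are possibly empty monomials of bounded length in at most two of the operators $\tilde P_i$. Over all blocks there are at most $Cn^2$ such monomials.

For a fixed nonempty $u$,
$$\sum_{y,p}\|\Delta_{y,p}u\psi_r\|^2\le3s\|u\psi_r\|^2\le3s\eta_r .$$
For empty $u$, the blocks in question satisfy $\Delta_{y,p}\psi_r=\Delta_{y,p}Q_y\psi_r$, which gives the same bound. Summing over $u$ proves the claim. ∎

### 4. The penalty from the tests

For a test pair $x$, define
$$\tau_x=\tfrac12\sum_\alpha\langle\Pi_x\psi|A_x(\alpha)\otimes G_x^0(\alpha)|\Pi_x\psi\rangle .$$

**Lemma 7.** $\displaystyle K\varepsilon\le2\sum_{x\text{ test}}\tau_x+54s\,\eta .$

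*Proof.* Let $x=\{p,q\}$ test the bits $i,j$. Then $d(p)=R_i$ and $d(q)=R_j$, so $\varepsilon_{ij}(\Pi_x\psi)\le\tau_x$.

Let $E_x$ be the sum of $M(r)$ over the triples $r$ with no defect in $x$. Alice may measure $E_x$ before guessing, so
$$\varepsilon_{ij}(\psi)\le\varepsilon_{ij}(E_x\psi)+\varepsilon_{ij}((1-E_x)\psi).$$

For the first term, note that $\varepsilon_{ij}$ is a minimum of quadratic forms whose operators lie between 0 and 2. This gives
$$\varepsilon_{ij}(E_x\psi)\le2\tau_x+4\|(\Pi_x-E_x)\psi\|^2 .$$
Telescoping over the six factors of $\Pi_x$,
$$\|(\Pi_x-E_x)\psi\|^2=\sum_r\|(\Pi_x-\Pi_x(r))\psi_r\|^2\le6\sum_r\sum_{y,\,p\in x}\|\tilde\Delta_{y,p}\psi_r\|^2 .$$
Since $\sum_p\tilde\Delta_{y,p}^2\le2sQ_y$, these norms sum over $x$ to at most $12s\eta$.

For the second term, Alice guesses using $M$. This bounds it by $2\sum\eta_r$, the sum running over triples with a defect in $x$. Summed over $x$, that is at most $6s\eta$.

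Each pair of bits has $K$ test pairs, so adding the bounds proves the lemma. ∎

### 5. Conclusion

Insert Lemma 5 into (C1), and discard the nonnegative $G_x^0$ terms of the single-point blocks. Lemmas 6, 7 and 4 then give, in turn,
$$W\le\beta+Cn^2s\,\eta-\sum_{x\text{ test}}\tau_x\le\beta+Cn^2s\,\eta-\frac K2\varepsilon\le\beta+\Big(Cn^7s-\frac K2\Big)\varepsilon .$$
Here $n^7s=O(k^716^k)$, while $K=32^k$. For large $k$ the last bracket is negative, so $W\le\beta$ for every quantum behavior. Together with Appendix B, this proves Theorem 2. ∎
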